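\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,mathrsfs}
\usepackage{enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}
  {\z@}{-.9\baselineskip}{.35\baselineskip}{\normalfont\bfseries}}
\makeatother

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\KE}{\mathrm{KE}}
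\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[K\"ahler--Einstein Metrics on Common Zeros]
{K\"ahler--Einstein Metrics\\ on Common Zeros of Gaussian Holomorphic Sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(Z_N\) be the common-zero set of \(k<m\) independent standard
Gaussian holomorphic sections of \(L^N\), where \(L\) is a positive line
bundle over a compact K\"ahler manifold \((M,\omega)\) of dimension \(m\).
For large \(N\), the manifold \(Z_N\) has a unique K\"ahler--Einstein
metric of Ricci curvature \(-1\).  We determine the asymptotic geometry of
this metric.  It converges locally, and in the sense of
Benjamini--Schramm, to a complete K\"ahler--Einstein metric on the
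common-zero set of \(k\) Gaussian entire functions on \(\C^m\).  Smooth
statistics of its volume measure satisfy a central limit theorem, with
variance asymptotic to \(\kappa_{m,k}N^{m-2}\|\Delta f\|_{L^2}^2\) for a
universal \(\kappa_{m,k}>0\).  Its \(j\)-th Laplace eigenvalue is
asymptotic to \((m-k)\lambda_j(M,\omega)/(2kmN)\), and the reciprocals of
these two numbers differ by at most a power of \(\log N\), uniformly in
\(j\).  When \(Z_N\) is a curve of genus \(\mathsf g\), its hyperbolic
systole is asymptotic to \(4\pi^2/\log\mathsf g\).  In particular, the
hyperbolic metric of a random plane curve of degree \(N\) has systole
asymptotic to \(2\pi^2/\log N\) and spectral gap asymptotic to \(3/N\),
which is asymptotically the largest possible for a plane curve.
\end{abstract}

\maketitle

\section{Introduction}

Ancona and Gayet~\cite{AG1} studied zero sets of random holomorphic
sections as an algebraic counterpart of Mirzakhani's random hyperbolic
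surfaces~\cite{Mi}, and asked for the laws of their metric invariants.
Their work, like the central limit theorems of Shiffman and
Zelditch~\cite{SZ10} and Guo~\cite{Guo}, concerns the geometry that a zero
set inherits from the ambient manifold.  A zero set of large degree also
has a metric determined by its complex structure alone.  This is its
K\"ahler--Einstein metric, which for a curve is the hyperbolic metric.  We
find the local limit, the volume fluctuations and the low spectrum of this
metric in every dimension and codimension, and its systole in the case of
curves.

Let \((L,h)\) be a positive Hermitian holomorphic line bundle over a
connected compact complex manifold \(M\) of dimension \(m\geqslant2\), and
put \(\omega:=\pi c_1(L,h)\).  Our convention is that
\(\frac{\sqrt{-1}}2\sum\dd z_a\wedge\dd\bar z_a\) is the K\"ahler form of
the Euclidean metric.  A standard Gaussian section of \(L^N\) has
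independent \(\mathcal N_\C(0,1)\) coefficients in a basis of
\(H^0(M,L^N)\) that is orthonormal for \(h^N\) and \(\omega^m/m!\).  Fix
\(1\leqslant k\leqslant m-1\), take independent such sections
\(s_1^N,\ldots,s_k^N\), and set
\[
 Z_N:=\{s_1^N=\cdots=s_k^N=0\},\qquad n:=m-k.
\]
For large \(N\), the theorems of Bertini and Lefschetz show that \(Z_N\)
is almost surely a connected manifold of dimension \(n\).  Its canonical
bundle \((K_M\otimes L^{kN})|_{Z_N}\) is ample.  By the theorem of
Aubin~\cite{Au} and Yau~\cite{Y1}, there is a unique K\"ahler form
\(\omega_\KE\) on \(Z_N\) with
\[
 \Ric(\omega_\KE)=-\omega_\KE.
\]
For \(n=1\) it has Gaussian curvature \(-1\).  Write
\(\dd V_\KE=\omega_\KE^n/n!\).

\paragraph{The local limit}
Let \(F_\infty:\C^m\to\C^k\) have independent components, each distributed
as \(\sum_\gamma\zeta_\gamma z^\gamma/\sqrt{\gamma!}\) with independent
\(\mathcal N_\C(0,1)\) coefficients.  Its zero set \(Z_\infty\) is the
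scaling limit of \(Z_N\) at distances of order \(N^{-1/2}\)~\cite{BSZ}.
The metric \(\omega_\KE\) solves a nonlinear equation on the whole of
\(Z_N\), but it too has a universal limit at this scale.

\begin{maintheorem}\label{thm:local}
\leavevmode
\begin{enumerate}
\item Almost surely, \(Z_\infty\) is a nonempty connected complex manifold
and has a unique complete K\"ahler metric \(\omega_\infty\) with
\(\Ric(\omega_\infty)=-\omega_\infty\).
\item Let \(x_N\in M\), and view \(Z_N\) in the chart at \(x_N\) dilated
by \(\sqrt N\), as in Section~\ref{sec:scaling}.  The sections can be
coupled with \(F_\infty\) so that
\((Z_N,\omega_\KE)\to(Z_\infty,\omega_\infty)\) in probability, smoothly
on compact subsets of \(\C^m\).
\item If \(p_N\in Z_N\) is sampled from the normalized measure
\(\dd V_\KE\), then \((Z_N,\omega_\KE,p_N)\) converges in law in the
smooth pointed topology.  The limit is \((Z_\infty,\omega_\infty)\) under
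the Palm distribution of its volume measure.
\end{enumerate}
\end{maintheorem}

\paragraph{Fluctuations of the volume measure}
For a fixed real \(\mathscr C^3\) form \(\phi\) of bidegree \((n,n)\) with
\(\partial\bar\partial\phi\not\equiv0\), the statistic \(\int_{Z_N}\phi\)
is asymptotically normal, by~\cite{SZ10} for \(k=1\) and by~\cite{Guo} for
\(k\geqslant2\).  That statistic is linear in the current \([Z_N]\).  We
consider the nonlinear statistic
\[
 X_N^f:=\int_{Z_N}f\,\dd V_\KE,\qquad f\in\mathscr C^3(M,\R).
\]
All Laplacians below are nonnegative Laplace--Beltrami operators.

\begin{maintheorem}\label{thm:clt}
There is a constant \(\kappa_{m,k}>0\), depending only on \(m,k\), such
that for every nonconstant \(f\in\mathscr C^3(M,\R)\),
\begin{align*}
 \E X_N^f&=\frac{(2k)^n}{\pi^kn!}N^m\int_Mf\omega^m+O(N^{m-1}),\\
 \Var X_N^f&=N^{m-2}\left[\kappa_{m,k}
 \int_M(\Delta_\omega f)^2\frac{\omega^m}{m!}+o(1)\right],
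\end{align*}
and
\[
 \frac{X_N^f-\E X_N^f}{\sqrt{\Var X_N^f}}
 \xrightarrow{\ d\ }\mathcal N_\R(0,1).
\]
\end{maintheorem}

\paragraph{Spectrum and systole}
Write \(0=\lambda_0<\lambda_1\leqslant\cdots\) for the Laplace eigenvalues
of a connected compact Riemannian manifold, repeated according to
multiplicity.

\begin{maintheorem}\label{thm:spectrum}
There is a constant \(C\) such that, with probability \(1-O(N^{-A})\) for
every \(A>0\),
\[
 \sup_{j\geqslant1}\left|\frac1{\lambda_j(Z_N,\omega_\KE)}
 -\frac{2km}{n}\,\frac N{\lambda_j(M,\omega)}\right|
 \leqslant(\log N)^C.
\]
\end{maintheorem}

The metric \(\omega\) plays no part in the definition of \(\omega_\KE\),
and enters only through the law of \(Z_N\).  Thus the abstract varieties
\(Z_N\) almost surely determine the spectrum of the metric used to sample
them.  By the uniformity in \(j\), their eigenvalues in the range
\(N^{-1}\ll\lambda\ll(\log N)^{-C}\) obey a Weyl law of real dimension
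\(2m\), although \(Z_N\) has real dimension \(2n\).

The systole \(\sys\) of a compact hyperbolic surface is the length of its
shortest closed geodesic.

\begin{maintheorem}\label{thm:systole}
Let \(k=m-1\), and let \(\mathsf g_N\) be the genus of \(Z_N\).  There is
a constant \(C\) such that, with probability tending to one,
\[
 \left|\frac{4\pi^2}{\sys(Z_N,\omega_\KE)}-\log\mathsf g_N\right|
 \leqslant C\log\log\mathsf g_N.
\]
\end{maintheorem}

For \(\mathcal O(1)\to\mathbb{CP}^m\) with the Fubini--Study metric, the
sections are Kostlan polynomials and the ambient eigenvalues are
\(4l(l+m)\), \(l\geqslant0\).  The inequality of Bourguignon, Li and
Yau~\cite{BLY} gives
\[
 \lambda_1(Z,\omega_\KE)\leqslant\frac{2n(m+1)}{m(kN-m-1)}
\]
for every smooth complete intersection \(Z\) of \(k\) hypersurfaces of
large degree \(N\).  Main Theorem~\ref{thm:spectrum} shows that a random
one attains this bound asymptotically.  For plane curves, the last two
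theorems read as follows.

\begin{cor}
Give a random Kostlan plane curve of degree \(N\) its hyperbolic metric.
Then, in probability,
\[
 N\lambda_1\longrightarrow3,\qquad (\log N)\sys\longrightarrow2\pi^2.
\]
More generally, \(N\lambda_j\) tends to the \(j\)-th term of the
nondecreasing sequence in which \(l(l+2)\), \(l\geqslant1\), occurs
\((l+1)^3\) times.
\end{cor}

\paragraph{Proof strategy}
Adjunction writes the Einstein condition as a Monge--Amp\`ere equation on
\(Z_N\) whose only random coefficient is the Jacobian \(J\) of the
sections.  Near almost singular points, \(J\) is small and the induced
curvature is large.  We use estimates that do not involve this curvature.
With an ambient barrier, the maximum principle of Aubin and Yau and the
Chern--Lu inequality~\cite{Lu,Y2} control the solution at a point by a
weighted supremum of \(|\log J|\) around that point.  This supremum has
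exponential tails, uniformly in \(N\).  Compactness then gives the local
limit.

A second barrier shows that the metric in a microscopic ball is
insensitive to resampling the sections far away.  Combined with almost
independence, in the spirit of Nazarov and Sodin~\cite{NS}, this gives the
variance asymptotic and the CLT.  Positivity of \(\kappa_{m,k}\) comes
from unitary invariance and the behaviour of the potential under
multiplication of the sections by a scalar.

For the spectrum, we must exclude small eigenvalues caused by sheets of
\(Z_N\) that are close in \(M\) but poorly connected in \(Z_N\).  We
localize Bott's Morse-theoretic proof of the Lefschetz theorem~\cite{Bo}
to a spherical shell.  Every point is surrounded by a small shell on which
the sections are quantitatively transverse.  Connectedness in the shell
and a bounded K\"ahler potential inside it yield a local Poincar\'e
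inequality.  Functions of low energy on \(Z_N\) are therefore close to
functions on \(M\).  Finally, we show that short geodesics force the
Jacobian to be small, and we construct short geodesics from approximate
nodes.

\paragraph{Related results}
Shiffman and Zelditch proved equidistribution and variance asymptotics for
the zero currents~\cite{SZ99,SZ08,SZ10}.  For the induced metric,
Gayet~\cite{Ga} showed that short noncontractible loops occur with
uniformly positive probability, by implanting a fixed local model.  We use
this idea in Section~\ref{sec:systole}.  Also for the induced metric,
Ancona and Gayet bounded the systole, curvature and spectral
gap~\cite{AG1}, and later improved the lower bound for the gap of curves
by estimating the Cheeger constant~\cite{AG2}.  We know of no earlier
asymptotic results for the K\"ahler--Einstein metric of \(Z_N\), even for
plane curves.

Weil--Petersson random surfaces of large genus behave differently.  They
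converge locally to the hyperbolic plane~\cite{Mi}, their systole has a
nondegenerate limit law~\cite{MP}, and their spectral gap tends to
\(1/4\)~\cite{AM}.  All three properties fail for the curves \(Z_N\); see
Remark~\ref{rmk:not-plane} for the first.

\paragraph{Organization}
Section~\ref{sec:gaussian} collects the Gaussian estimates, and
Section~\ref{sec:MA} treats the Monge--Amp\`ere equation.
Sections~\ref{sec:local}, \ref{sec:clt}, \ref{sec:spectrum}
and~\ref{sec:systole} prove the four main theorems in order.

\section{Gaussian estimates at the Bergman scale}\label{sec:gaussian}

We rescale \(M\) so that the correlation length is one.  We then derive
transversality and resampling estimates from two standard properties of
the Bergman kernel.

\subsection{Scaling conventions and kernel estimates}\label{sec:scaling}

From now on \(N\) is sufficiently large.  Unless another metric is named,
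the distance \(d\), balls \(B(x,R)\), tensor norms and volume \(\dd V\) on
\(M\) refer to \(\omega_N:=N\omega\).  Constants \(c,C>0\) depend only on
\((M,L,h)\) and on their subscripts, and may change from line to line.  We
write \(\|\cdot\|_p\) for the \(L^p\)-norm of a random variable, and set
\[
 \ddc:=\tfrac{\sqrt{-1}}2\partial\bar\partial,\qquad
 \omega_0:=\ddc|z|^2,\qquad
 s:=(\pi/N)^{m/2}(s_1^N,\ldots,s_k^N),\qquad Z:=Z_N.
\]

At each \(x\in M\) choose holomorphic coordinates unitary at \(x\) and a
preferred holomorphic frame of \(L\), with bounds uniform in \(x\).
Dilating by \(\sqrt N\) gives the \emph{scaled chart} at \(x\).  It
consists of coordinates \(z\), \(|z|<c\sqrt N\), and a frame \(e\) of
\(L^N\) with \(|e|^2=\exp(-\varphi)\), where
\[
 \varphi=|z|^2+O(|z|^3/\sqrt N),\qquad
 \omega_N=\ddc\varphi=\omega_0+O(|z|/\sqrt N).
\]
Moreover, \(\varphi\to|z|^2\) smoothly on compact sets.  In this chart we
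write \(s=Fe\).  For holomorphic sections \(v\) of \(L^N\), Cauchy's
estimates give
\begin{equation}\label{eq:cauchy}
 \|v\|_{\mathscr C^j(B(x,R))}\leqslant C_{j,R}\|v\|_{L^2(B(x,R+1))}.
\end{equation}
Fix a maximal \(1\)-separated set \(\mathcal X\subset M\).  It has
\(O(N^m)\) points, and at most \(CR^{2m}\) of them lie in a ball of radius
\(R\geqslant1\).

Let \(\mathsf K_N\) be the covariance kernel of one component of \(s\).
It is \((\pi/N)^m\) times the Bergman kernel.

\begin{thm}[{\cite[Theorem~2.4 and Propositions~2.6--2.7]{SZ08}}]
\label{thm:kernel}
\leavevmode
\begin{enumerate}
\item The covariance of each component of \(F\) converges to
\(\exp(z\cdot\bar w)\), uniformly on compact sets and uniformly in the
centre of the chart.
\item For every \(A>0\), one has
\(|\mathsf K_N(x,y)|\leqslant C_A(e^{-d(x,y)^2/4}+N^{-A})\) on \(M^2\).
\end{enumerate}
\end{thm}

By (i), the covariance matrix of the jet \((s(y),\nabla s(y))\) is bounded
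above and below, uniformly in \(y\) and \(N\).

\subsection{Transversality and resampling}

Let \(\sigma(y)\) be the least of the \(k\) singular values of the complex
linear map \(\nabla s(y)\), and let \(J(y)\) be their product.  Define
\[
 T(x):=1+\|s\|_{\mathscr C^2(B(x,2))},\qquad
 H(x):=1+\sup_{y\in Z}\bigl(|\log J(y)|-d(x,y)\bigr)_+.
\]
The function \(H\) is \(1\)-Lipschitz on \(M\).

For \(y\in Z\), split the scaled chart at \(y\) as \(z=(z',z'')\), with
\(z'\) tangent and \(z''\) normal to \(Z\).  If
\(\eta\leqslant c\sigma(y)/T(y)\), the implicit function theorem shows
that \(Z\cap\{|z'|<\eta,\ |z''|<\eta\}\) is the graph of a holomorphic map
on \(\{|z'|<\eta\}\) with derivative at most one.  We call this set the
\emph{patch} of radius \(\eta\) at \(y\).  It contains
\(Z\cap B(y,\eta/2)\).

\begin{lem}\label{lem:tails}
For all \(x\in M\) and \(t,\delta>0\),
\[
 \Pp(T(x)>t)\leqslant Ce^{-ct^2},\qquad
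 \Pp\Bigl(\inf_{B(x,1)}(|s|+\sigma)\leqslant\delta\Bigr)\leqslant C\delta,
 \qquad
 \Pp(H(x)>t)\leqslant Ce^{-ct}.
\]
The same bounds hold for \(F_\infty\) on \(\C^m\), with \(\varphi=|z|^2\).
\end{lem}

\begin{proof}
By~\eqref{eq:cauchy} and Minkowski's inequality,
\(\|T(x)\|_p\leqslant C\sqrt p\) for \(p\geqslant2\).  This proves the
first bound.

If \(\sigma(y)\leqslant\delta\), some row of \(\nabla s(y)\) is within
\(\sqrt k\,\delta\) of the span of the other rows.  That span has
codimension at least \(n+1\).  Since the components of \(s\) are
independent and have nondegenerate jets,
\begin{equation}\label{eq:small-sigma}
 \Pp\bigl(\sigma(y)\leqslant\delta\mid s(y)\bigr)\leqslant C\delta^{2n+2},
 \qquad
 \Pp\bigl(|s(y)|+\sigma(y)\leqslant\delta\bigr)\leqslant C\delta^{2m+2}.
\end{equation}
Let \(\delta<1\) and \(t=\delta^{-1/(2m)}\).  If \(T(x)\leqslant t\) and
the infimum in the statement is at most \(\delta\), then
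\(|s|+\sigma\leqslant C\delta\) on a subset of \(B(x,2)\) of volume at
least \(c(\delta/t)^{2m}\).  By Markov's inequality, this has probability
at most \(Ct^{2m}\delta^2=C\delta\).  The first bound covers the event
\(T(x)>t\).

On \(Z\cap B(y,1)\) we have \(\sigma^k\leqslant J\leqslant CT(y)^k\).
Hence \(\sup_{Z\cap B(y,1)}|\log J|\) exceeds \(t\) with probability at
most \(Ce^{-ct}\).  If \(H(x)>t\geqslant3\), this supremum exceeds
\(t-2+d(x,y)\) for some \(y\in\mathcal X\).  Summing over \(y\) proves the
last bound.  The argument applies equally to \(F_\infty\), whose
covariance is \(\exp(z\cdot\bar w)\) in a preferred frame at any centre.
\end{proof}

Let \(W\) be complex white noise on \((M,\dd V)\) with values in
\(L^N\otimes\C^k\).  Since \(\pi^{-m}\mathsf K_N\) is the kernel of an
orthogonal projection in \(L^2(\dd V)\), we may realize \(s\) as
\[
 s(y)=\pi^{-m/2}\int_M\mathsf K_N(y,w)\,W(\dd w).
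\]
For a Borel set \(E\), let \(s^E\) be obtained by keeping \(W\) on \(E\)
and replacing it by an independent copy on \(M\setminus E\).  Then \(s^E\)
is holomorphic and has the law of \(s\).  For disjoint sets \(E_i\), we
use independent copies, so that the sections \(s^{E_i}\) are independent.

\begin{lem}\label{lem:resample}
If \(B(x,t)\subset E\) and \(t\geqslant10\), then for every \(A>0\),
\[
 \E\|s-s^E\|_{\mathscr C^1(B(x,3))}^2\leqslant C_A(e^{-ct^2}+N^{-A}).
\]
\end{lem}

\begin{proof}
We have \(\E|s(y)-s^E(y)|^2=2k\pi^{-m}\int_{M\setminus E}
|\mathsf K_N(y,w)|^2\dd V(w)\).  Apply Theorem~\ref{thm:kernel}(ii) for
\(y\in B(x,4)\), and then~\eqref{eq:cauchy}.
\end{proof}

\section{The Monge--Amp\`ere equation on the zero set}\label{sec:MA}

We bound the K\"ahler--Einstein metric at \(x\) in terms of \(H(x)\) and
\(T(x)\).  These estimates are deterministic.  We then write the currents
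defined by its powers as smooth forms plus exact terms with controlled
potentials.

\subsection{Pointwise estimates}

Set
\[
 \Omega:=\frac{\omega_\KE}{2k},\qquad
 \beta:=\omega_N-\frac{\Ric(\omega)}{2k},\qquad
 \square:=\tr_\Omega\ddc=-\tfrac14\Delta_\Omega.
\]
Thus \(|\beta-\omega_N|\leqslant C/N\).  The determinant of \(\nabla s\)
is a holomorphic isomorphism from the determinant of the normal bundle of
\(Z\) to \(L^{kN}|_Z\), and its norm is \(J\).  Comparing curvatures gives
the adjunction formula
\[
 \Ric(\omega_N|_Z)=\Ric(\omega)-2k\omega_N-2\,\ddc\log J^2
 \quad\text{on }Z.
\]
Define \(\psi\in\mathscr C^\infty(Z)\) by the first identity below.  The
second follows by taking Ricci forms and using \(\Ric(\Omega)=-2k\Omega\):
\begin{equation}\label{eq:MA}
 \Omega^n=e^{k\psi}J^{-2}\omega_N^n,\qquad \Omega=\beta+\ddc\psi.
\end{equation}

To localize the maximum principle, fix a smooth embedding \(\iota\) of
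\(M\) in a Euclidean space.  For a small fixed \(c_0>0\), the functions
\(\rho_x(y):=c_0N|\iota(x)-\iota(y)|^2\) satisfy
\begin{equation}\label{eq:barrier}
\begin{gathered}
 c\,d(x,y)^2\leqslant\rho_x(y)\leqslant C\,d(x,y)^2,\qquad
 |\nabla\rho_x(y)|\leqslant C\,d(x,y),\\
 -\tfrac14\omega_N\leqslant\ddc\rho_x\leqslant\tfrac14\omega_N.
\end{gathered}
\end{equation}

\begin{pro}\label{pro:apriori}
Let \(x\in Z\).
\begin{enumerate}
\item One has \(|\psi(x)|\leqslant CH(x)\) and
\(e^{k\psi(x)}\leqslant C\sup_ZJ^2\).
\item If \(H(x)\leqslant2\sqrt N\), then
\(\omega_N|_Z\leqslant CH(x)\,\Omega\) at \(x\).
\item Suppose that \(H(x)\leqslant\sqrt N\), and set
\(K=T(x)+e^{H(x)}\).  There is a patch of radius \(K^{-C}\) at \(x\) on
which the derivatives of order \(j\) of \(\Omega\) and \(\psi\), in the
coordinates \(z'\), are bounded by \(K^{C_j}\) for every \(j\geqslant0\).
\end{enumerate}
\end{pro}

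\begin{proof}
(i) Let \(y\) be a maximum point of \(\psi-\rho_x\) on \(Z\).  At \(y\) we
have \(\Omega\leqslant\beta+\ddc\rho_x\leqslant2\omega_N\), so
\(k\psi(y)\leqslant\log J(y)^2+C\).  Therefore
\[
 k\psi(x)\leqslant\log J(y)^2-k\rho_x(y)+C
 \leqslant2H(x)+2d(x,y)-c\,d(x,y)^2+C\leqslant CH(x).
\]
The first inequality also gives the bound for \(e^{k\psi}\).  At a minimum
point of \(\psi+\rho_x\) we have
\(\Omega\geqslant\beta-\ddc\rho_x\geqslant\omega_N/2\).  The same
computation gives \(\psi(x)\geqslant-CH(x)\).

(ii) Put \(u=\tr_\Omega\omega_N\).  The Ricci curvature of \(\Omega\) is a
fixed constant, and the bisectional curvature of \((M,\omega_N)\) is at
most \(C/N\).  The Chern--Lu inequality~\cite{Lu,Y2} for the inclusion
\(Z\to M\) therefore reads
\[
 \square\log u\geqslant-C-CN^{-1}u.
\]
By~\eqref{eq:MA} and~\eqref{eq:barrier},
\(\square(\psi+\rho_x)\leqslant n-u/2\).  Let \(y\) be a maximum point of
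\(\log u-(\psi+\rho_x)/H(x)\).  Then
\[
 0\geqslant-C+\Bigl(\frac1{2H(x)}-\frac CN\Bigr)u(y),
\]
so \(u(y)\leqslant CH(x)\).  By (i) and the Lipschitz property of \(H\),
\[
 \psi(x)-\psi(y)-\rho_x(y)\leqslant
 C\bigl(H(x)+d(x,y)\bigr)-c\,d(x,y)^2\leqslant CH(x).
\]
The choice of \(y\) now gives \(\log u(x)\leqslant\log u(y)+C\).

(iii) Since \(\sigma(x)\geqslant cJ(x)T(x)^{1-k}\), a patch of radius
\(K^{-C}\) exists.  On this patch, (ii) bounds the eigenvalues of
\(\Omega\) from below, while (i) and~\eqref{eq:MA} bound their product
from above.  Hence \(K^{-C}\omega'\leqslant\Omega\leqslant K^C\omega'\),
where \(\omega'=\ddc|z'|^2\).

We recall Calabi's estimate to exhibit its polynomial dependence on \(K\);
compare~\cite{SW}.  Let \(\Psi\) be the difference of the Levi-Civita
connections of \(\Omega\) and \(\omega'\).  Since \(\Omega\) is Einstein
with negative constant and \(\omega'\) is flat, the Bochner formulas give
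\[
 \square|\Psi|^2\geqslant|\nabla\Psi|^2+|\bar\nabla\Psi|^2-C|\Psi|^2,
 \qquad
 \square\tr_{\omega'}\Omega\geqslant K^{-C}|\Psi|^2,
\]
with norms and derivatives taken for \(\Omega\).  Take a cutoff \(\chi\)
supported in the patch and equal to one on the patch of half the radius.
Cauchy--Schwarz gives \(\square(\chi^2|\Psi|^2)\geqslant-K^C|\Psi|^2\).
Thus \(\chi^2|\Psi|^2+K^{C'}\tr_{\omega'}\Omega\) is subharmonic for large
\(C'\), and the maximum principle bounds the first derivatives of
\(\Omega\) by \(K^C\) on the smaller patch.

At any point of a still smaller patch, make a linear change of coordinates
that normalizes \(\Omega\), and dilate a ball of radius \(K^{-C}\) to unit
size.  The Einstein equation becomes a uniformly elliptic system for the
coefficients of \(\Omega\), whose first derivatives are now bounded by a
constant.  Interior elliptic estimates bound all higher derivatives.
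Undoing the changes of variables costs powers of \(K\).  The first identity
in~\eqref{eq:MA} then bounds the derivatives of \(\psi\).
\end{proof}

\subsection{Potentials and their local masses}

On \(M\setminus Z\), let
\(\alpha:=\omega_N+\ddc\log|s|^2\).  It is the pullback of the
Fubini--Study form by \([s]:M\setminus Z\to\mathbb{CP}^{k-1}\).  The
Poincar\'e--Martinelli formula~\cite[Section~1]{GK} says that the forms
\(\alpha^i\) and \(\log|F|^2\alpha^i\) are locally integrable for \(i<k\),
that \(\ddc(\log|F|^2\alpha^i)=\alpha^{i+1}\) for \(i<k-1\), and that
\(\ddc(\log|F|^2\alpha^{k-1})=\pi^k[Z]\).  Consequently,
\begin{equation}\label{eq:Gamma}
 [Z]=\pi^{-k}\omega_N^k+\ddc\Gamma,\qquad
 \Gamma:=\pi^{-k}\log|s|^2\sum_{i=0}^{k-1}\alpha^i\wedge\omega_N^{k-1-i}.
\end{equation}
Together with~\eqref{eq:MA}, this gives, for \(0\leqslant j\leqslant n\),
\begin{equation}\label{eq:Xi}
\begin{aligned}
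 \Omega^j\wedge[Z]&=\pi^{-k}\omega_N^k\wedge\beta^j+\ddc\Xi_j,\\
 \Xi_j&:=\Gamma\wedge\beta^j
 +\psi\sum_{i=0}^{j-1}\Omega^i\wedge\beta^{j-1-i}\wedge[Z].
\end{aligned}
\end{equation}
The value \(\Gamma(y)\) is a function of \((s(y),\nabla s(y))\), and
\(|\alpha|\leqslant C|\nabla s|^2/|s|^2\).  Since \(|s(y)|^{-q}\) is
integrable for \(q<2k\),
\begin{equation}\label{eq:Gamma-moment}
 \E|\Gamma(y)|^{1+1/(2k)}\leqslant C.
\end{equation}

Call a family of random variables \(Y\) \emph{tame} if
\(\|Y\|_p\leqslant(Cp)^C\) for all \(p\geqslant1\), with one constant
\(C\) for the family.  Finite sums and products of tame families are tame.
By Lemma~\ref{lem:tails}, \(T(x)\) and \(H(x)\) are tame.

\begin{lem}\label{lem:mass}
For \(0\leqslant j\leqslant n\), the masses of \(\Omega^j\wedge[Z]\) and
\(\Xi_j\) in \(B(x,1)\) are tame, uniformly in \(x\) and \(N\).
\end{lem}

\begin{proof}
We first treat \(\Gamma\) and \([Z]\) by induction on the number \(k\) of
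sections, adapting the conditioning argument used for second moments
in~\cite[Section~8]{Guo}.  Let \(Z^{(i)}\) be the zero set of the first
\(i\) components of \(s\), with \(Z^{(0)}=M\), and let \(B=B(x,1)\).  For
\(i<k\), Crofton's formula on \(\mathbb{CP}^{k-1}\) expresses
\((\alpha/\pi)^i\) as the average of the currents \([Z^{(i)}]\) associated
with the unitary transforms of \(s\).  These transforms preserve \(|s|\)
and the law of \(s\).  Minkowski's inequality gives
\[
 \Bigl\|\int_B\bigl|\log|s|\bigr|\,\alpha^i\wedge\omega_N^{m-i}\Bigr\|_p
 \leqslant
 C\Bigl\|\int_{Z^{(i)}\cap B}\bigl|\log|s|\bigr|\,\omega_N^{m-i}\Bigr\|_p
 \leqslant Cp\,\|\vol(Z^{(i)}\cap B)\|_p.
\]
For the last step, condition on the first \(i\) components.  At a point of
\(Z^{(i)}\), the variable \(|s|\) is then the norm of a nondegenerate
Gaussian vector in \(\C^{k-i}\), so its logarithm has \(L^p\)-norm at most
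\(Cp\).  By induction, the mass of \(\Gamma\) in \(B\) is tame.  Pairing
\eqref{eq:Gamma} with \(\chi\omega_N^n\), where \(\chi\) is a cutoff
supported in \(B(x,2)\) and equal to one on \(B\), gives the same
conclusion for \([Z]\).

Now argue by induction on \(j\).  Proposition~\ref{pro:apriori}(i) shows
that \(\sup_{Z\cap B}|\psi|\) is tame.  The mass of \(\Xi_j\) is therefore
tame by its definition.  Pairing the first identity in~\eqref{eq:Xi} with
\(\chi\omega_N^{n-j}\) bounds the mass of the positive current
\(\Omega^j\wedge[Z]\).
\end{proof}

\section{A local Lefschetz lemma and the scaling limit}\label{sec:local}

The first result of this section gives connectedness of a zero set inside
a shell.  We use it here for \(Z_\infty\), and in
Section~\ref{sec:spectrum} for \(Z_N\).

\subsection{Connectedness in a shell}

For a given radius \(R\), write
\(S_t:=\{z\in\C^m:\bigl||z|-R\bigr|<t\}\).

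\begin{lem}\label{lem:lefschetz}
Let \(r\) be sufficiently large in terms of \(m\), and let
\(R\geqslant10r\).  Near \(\overline S_{3r}\), let \(\varphi\) be smooth
with \(\omega_0/2\leqslant\ddc\varphi\leqslant2\omega_0\), and let \(F\) be
a holomorphic map to \(\C^k\), \(k<m\).  Define
\(|s|^2=|F|^2e^{-\varphi}\) and \(\sigma\) as above, using the metric
\(\ddc\varphi\), and put \(Z=F^{-1}(0)\).  Suppose that
\[
 |s|\leqslant e^r,\qquad |s|+\sigma\geqslant e^{-r}
 \qquad\text{on }S_{3r}.
\]
Then \(Z\cap\overline S_{2r+2}\) has a nonempty connected subset containing
\(Z\cap S_r\).
\end{lem}

\begin{proof}
\step{A Morse function}
Set
\[
 q=\tfrac14(|z|-R)^2+\lambda(z),\qquad G=|s|e^{q/2},
\]
where \(\lambda\) is real linear and \(|\lambda|+|\dd\lambda|\leqslant1\)
on \(S_{3r}\).  By Sard's theorem, we can choose \(\lambda\) so that
\(\log G^2\) is a Morse function on \(S_{3r}\setminus Z\).  Since \(|z|\)
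is plurisubharmonic, \(\ddc q\leqslant\omega_0/4\).  Therefore
\[
 \ddc\log G^2\leqslant\ddc\log|F|^2-\omega_0/4.
\]
The first term on the right has rank at most \(k-1\).  The Levi form of
\(\log G^2\) is thus negative on a complex subspace of dimension
\(n+1\geqslant2\).  If the real Hessian were nonnegative on a real
hyperplane \(V\), the Levi form would be nonnegative on the complex
hyperplane \(V\cap\sqrt{-1}\,V\).  Hence every critical point has Morse
index at least two.

\step{Confinement of the gradient flow}
Off \(Z\) we have \(\bigl|\nabla|s|\bigr|\geqslant\sigma\).  It follows
that
\begin{equation}\label{eq:gradient}
 |\nabla G|\geqslant e^{q/2}(\sigma-Cr|s|)\geqslant\tfrac14e^{q/2-r}
 \qquad\text{where }0<|s|\leqslant e^{-2r}.
\end{equation}
Follow the flow of \(-\nabla G^2\) from a point of \(S_r\).  Along the
trajectory, \(G\leqslant e^{r+1+r^2/8}\).  On \(S_{3r}\setminus S_{2r}\)
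we have \(e^{q/2}\geqslant e^{r^2/2-1}\), so \(|s|\leqslant e^{-2r}\) on
the part of the trajectory in this region.  By~\eqref{eq:gradient}, that
part has length at most \(4e^{2r+2-3r^2/8}<1\).  The trajectory therefore
stays in \(S_{2r+2}\).

\step{The limit map}
By~\eqref{eq:gradient}, there are only finitely many critical points in
\(\overline S_{2r+2}\setminus Z\).  A trajectory either converges to one of
them or satisfies \(G\to0\).  Once \(G<e^{-2r-1}\),
inequality~\eqref{eq:gradient} shows that the second alternative holds and
that the remaining length is at most \(C_rG\).  Thus the set \(O\) of
points of \(S_r\) whose trajectories converge to \(Z\) is open, and the
limit map \(O\to Z\cap\overline S_{2r+2}\) is continuous.

The relatively closed set \(S_r\setminus O\) lies in finitely many stable
manifolds of real codimension at least two.  Since \(S_r\) is connected,
\(O\) is nonempty and connected.  Its image is connected, and contains
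\(Z\cap S_r\) because the flow fixes \(Z\).
\end{proof}

\subsection{Convergence of the metrics}

We will use a continuous partition of unity.  Fix a smooth function
\(\chi\geqslant0\) supported in \([0,1)\) and equal to one near zero, and
put
\begin{equation}\label{eq:partition}
 \chi_x(y):=\frac{\chi(d(x,y))}{\int_M\chi(d(x',y))\,\dd V(x')},
 \qquad\text{so that}\qquad \int_M\chi_x(y)\,\dd V(x)=1.
\end{equation}
These functions are uniformly bounded in \(\mathscr C^1\).  In a scaled
chart, \(\chi_w(z)\) converges uniformly to \(\chi_\infty(z-w)\) for each
fixed \(w\), where \(\chi_\infty\) is radial and has integral one.

\begin{proof}[Proof of Main Theorem~\ref{thm:local}]
By Lemma~\ref{lem:tails}, zero is almost surely a regular value of
\(F_\infty\).  The same lemma and Borel--Cantelli show that
Lemma~\ref{lem:lefschetz} applies to \(F_\infty\), with \(R=10r\), for all
large integers \(r\).  In particular, \(Z_\infty\) is nonempty.  Its
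components are unbounded by the maximum principle, so any two of them meet
\(S_r\) for all large \(r\).  Hence \(Z_\infty\) is connected.

Let \(F_N\) represent \(s\) in the scaled chart at \(x_N\).  By
Theorem~\ref{thm:kernel}(i) and~\eqref{eq:cauchy}, \(F_N\to F_\infty\) in
law, smoothly on compact sets.  By Skorokhod's theorem we may assume almost
sure convergence.  Since \(F_N\) determines \(s\), this couples the
sections.  The implicit function theorem gives \(Z_N\to Z_\infty\)
smoothly on compact sets.

Fix an outcome and a subsequence along which \(H(x_N)\leqslant t<\infty\).
In the charts, \(H\leqslant t+2|z|\) and \(T\) is locally bounded.  By
Proposition~\ref{pro:apriori}, a further subsequence of \((\Omega,\psi)\)
converges smoothly on compact sets.  The limit
\((\Omega_\infty,\psi_\infty)\) satisfies
\[
 \Ric(\Omega_\infty)=-2k\,\Omega_\infty,\qquad
 \Omega_\infty\geqslant\frac{c\,\omega_0}{t+|z|}\quad\text{on }Z_\infty.
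\]
As \(Z_\infty\) is closed in \(\C^m\), the inequality makes
\(\Omega_\infty\) complete.  A complex manifold has at most one complete
K\"ahler--Einstein metric with a given negative Einstein constant, by Yau's
Schwarz lemma for volume forms~\cite{Y2,CY}.  Thus \(\Omega_\infty\) does
not depend on the subsequence, and by~\eqref{eq:MA} neither does
\(\psi_\infty\).

Lemma~\ref{lem:tails} and Fatou's lemma give \(\liminf H(x_N)<\infty\)
almost surely.  This proves (i), with \(\omega_\infty=2k\,\Omega_\infty\).
For each \(t\), we have shown almost sure convergence along the indices
with \(H(x_N)\leqslant t\).  Since \(\Pp(H(x_N)>t)\leqslant Ce^{-ct}\),
convergence in probability follows.  This proves (ii), and also the
convergence of \(\psi\).

For (iii), let \(\mathcal G\) be a bounded continuous function on the space
of complete connected pointed Riemannian manifolds.  The volume
\(\vol_\KE(Z_N)\) is deterministic and comparable to \(N^m\).
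By~\eqref{eq:partition},
\[
 \E\,\mathcal G(Z_N,p_N)=\frac1{\vol_\KE(Z_N)}\int_M
 \E\Bigl[\int_{Z_N}\chi_x(p)\,\mathcal G(Z_N,p)\,\dd V_\KE(p)\Bigr]\dd V(x).
\]
Because \(\omega_\infty\) is complete, the convergence in (ii) implies
smooth pointed convergence at any convergent sequence of base points.  The
inner integrals are uniformly integrable by Lemma~\ref{lem:mass}.  Along
every sequence \(x=x_N\), and therefore uniformly in \(x\), their
expectations converge to
\[
 \E\int_{Z_\infty}\chi_\infty(p)\,\mathcal G(Z_\infty,p)\,
 \frac{\omega_\infty^n}{n!}.
\]
Dividing by the same expression for \(\mathcal G=1\) gives the Palm
expectation of \(\mathcal G\).
\end{proof}

\section{Locality and the central limit theorem}\label{sec:clt}

Write \(\Xi=\Xi_n\), or \(\Xi(s)\) to indicate the sections.  For a real
\(\mathscr C^1\) form \(\theta\) of bidegree \((1,1)\) on \(M\), set
\(Y_N(\theta):=\langle\Xi,N\theta\rangle\).  The forms \(N\theta\) are
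bounded in \(\mathscr C^1\) for the metric \(\omega_N\).
By~\eqref{eq:Xi},
\begin{equation}\label{eq:X-Y}
 X_N^f=\frac{(2k)^n}{n!}\left[\pi^{-k}\int_Mf\,\omega_N^k\wedge\beta^n
 +\frac1NY_N(\ddc f)\right].
\end{equation}
We show that \(Y_N(\theta)\) is an integral of almost independent local
terms, and then determine its variance.

\subsection{Resampling the K\"ahler--Einstein metric}

\begin{pro}\label{pro:locality}
Let \(\ell\geqslant2\) and \(s'=s^{B(x,\ell)}\).  If \(\theta\) is a real
\((1,1)\)-form supported in \(B(x,1)\) with
\(\|\theta\|_{\mathscr C^1}\leqslant1\), then for every \(A>0\),
\[
 \|\langle\Xi(s)-\Xi(s'),\theta\rangle\|_2\leqslant C_A\ell^{-A}.
\]
\end{pro}

\begin{proof}
If \(\ell\) exceeds the diameter of \(M\), then \(s'=s\).  We may therefore
assume \(\ell\leqslant C\sqrt N\).  Both pairings are tame by
Lemma~\ref{lem:mass}.  It thus suffices to prove, for every \(A\) and all
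large \(\ell\), that their difference is \(O(\ell^{-A})\) with probability
\(1-O(\ell^{-A})\).  Objects associated with \(s'\) carry a prime.

By Lemmas~\ref{lem:tails} and~\ref{lem:resample}, there is \(a=a(A)\) such
that, for every fixed \(Q\), the bounds
\begin{equation}\label{eq:good-event}
 H,H'\leqslant a\log\ell,\qquad T,T'\leqslant\ell,\qquad
 |s-s'|+|\nabla s-\nabla s'|\leqslant\ell^{-Q}
\end{equation}
hold on \(B(x,\ell/2)\) with probability \(1-O(\ell^{-A})\).  Below, the
exponents \(C_a\) do not depend on \(Q\).  We take \(Q\) large in terms of
\(a\) and \(A\), and then take \(\ell\) large.

\step{The term containing \(\Gamma\)}
Fix \(y\in B(x,1)\).  Outside an event of probability \(O(\ell^{-A})\), we
have both~\eqref{eq:good-event} and \(|s(y)|\geqslant\ell^{-A}\).  For
large \(Q\), the formula in~\eqref{eq:Gamma} then gives
\(|\Gamma(y)-\Gamma'(y)|\leqslant\ell^{-A}\).  On the exceptional event use
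H\"older's inequality and~\eqref{eq:Gamma-moment}.  Since \(A\) is
arbitrary, \(\E|\Gamma(y)-\Gamma'(y)|\) decays faster than every power of
\(\ell\), uniformly in \(y\).  Integration in \(y\) and Markov's inequality
give the required bound for this term.

\step{Transport of the equation}
Assume~\eqref{eq:good-event}.  Every point of \(Z\cap B(x,\ell/3)\) has a
patch of radius \(\ell^{-C_a}\).  Over a patch of half this radius, \(Z'\)
is also a holomorphic graph, and the two graph maps differ by at most
\(\ell^{-Q+C_a}\).  The same holds with \(Z\) and \(Z'\) exchanged.  By
Cauchy's estimates and the implicit function theorem, the nearest-point
projection
\[
 \tau:Z\cap B(x,\ell/3)\longrightarrow Z'
\]
is a diffeomorphism onto its image, and this image contains
\(Z'\cap B(x,1)\).  In graph coordinates, \(\tau\) differs from the
identity by at most \(\ell^{-Q+C_a}\) in \(\mathscr C^3\).

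Set \(v=\psi'\circ\tau-\psi\) and
\(\widetilde\Omega=\Omega+\ddc v=\beta+\ddc(\psi'\circ\tau)\).
Proposition~\ref{pro:apriori}(iii) bounds \(\psi\) and \(\psi'\) in
\(\mathscr C^3\) by \(\ell^{C_a}\).  Hence
\(|\widetilde\Omega-\tau^*\Omega'|\leqslant\ell^{-Q+C_a}\), and the same
bound holds for \(\log(J'\circ\tau)-\log J\).  Using~\eqref{eq:MA} for both
zero sets and Proposition~\ref{pro:apriori}(i)--(ii), we obtain
\begin{equation}\label{eq:difference}
 \Bigl|\log\frac{\widetilde\Omega^n}{\Omega^n}-kv\Bigr|\leqslant\varepsilon,
 \qquad |v|\leqslant C_a\log\ell,\qquad
 \Omega,\widetilde\Omega\geqslant\frac{\omega_N}{C_a\log\ell},
\end{equation}
where \(\varepsilon=\ell^{-Q+C_a}\).

\step{The barrier}
On \(B(x,\ell/3)\), let \(b=2\varepsilon\exp(\ell^{-3/2}\rho_x)\).
By~\eqref{eq:barrier}, \(\ddc b\leqslant C\ell^{-1}b\,\omega_N\).  The
traces of \(\ddc b\) with respect to \(\Omega\) and \(\widetilde\Omega\)
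are therefore at most \(b/2\).  At distance \(\ell/4\) from \(x\), we have
\(b\geqslant2\varepsilon e^{c\sqrt\ell}>|v|\).

Suppose that \(v-b\) has a positive maximum on
\(Z\cap\overline B(x,\ell/4)\).  It is attained at an interior point, where
\(0<\widetilde\Omega\leqslant\Omega+\ddc b\).  There
\[
 kv\leqslant\log\frac{\widetilde\Omega^n}{\Omega^n}+\varepsilon
 \leqslant\tr_\Omega\ddc b+\varepsilon\leqslant b,
\]
which contradicts \(v>b\).  Exchanging \(\Omega\) and \(\widetilde\Omega\)
shows that \(-v\leqslant b\).  In particular,
\(|v|\leqslant C\varepsilon\) on \(Z\cap B(x,3)\).

\step{The terms containing \(\psi\)}
Interpolation with the \(\mathscr C^3\) bound on each patch gives
\(\|v\|_{\mathscr C^2}\leqslant\ell^{-Q/3+C_a}\) on \(Z\cap B(x,2)\).  A
cover by patches shows that this set has volume at most \(\ell^{C_a}\).
Pull back by \(\tau\) the integrals over \(Z'\) in
\(\langle\Xi(s'),\theta\rangle\).  They differ from the corresponding
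integrals over \(Z\) by at most \(\ell^{-Q/3+C_a}\), which is less than
\(\ell^{-A}\) for large \(Q\).
\end{proof}

\subsection{The variance and its positivity}

For a real \((1,1)\)-form \(\theta\), let \(\tr\theta\) be the trace of its
Hermitian matrix in an \(\omega\)-unitary frame.  Let \(\theta^\circ\) be
the trace-free part of this matrix, and write \(|\cdot|_{\mathrm{HS}}\) for
the Hilbert--Schmidt norm.

\begin{pro}\label{pro:variance}
There are \(q_1>0\) and \(q_2\geqslant0\), depending only on \(m,k\), such
that every real \(\mathscr C^1\) form \(\theta\) of bidegree \((1,1)\)
satisfies
\[
 \lim_{N\to\infty}N^{-m}\Var Y_N(\theta)
 =\int_M\bigl[q_1(\tr\theta)^2+q_2|\theta^\circ|_{\mathrm{HS}}^2\bigr]
 \frac{\omega^m}{m!}.
\]
\end{pro}

\begin{proof}
\step{Existence of the limit}
By~\eqref{eq:partition},
\begin{equation}\label{eq:local-terms}
 Y_N(\theta)=\int_MY_x\,\dd V(x),\qquad
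 Y_x:=\langle\Xi,\chi_xN\theta\rangle.
\end{equation}
The variables \(Y_x\) are tame.  If \(d(x,y)=2\ell\geqslant4\), the
sections \(s^{B(x,\ell)}\) and \(s^{B(y,\ell)}\) are independent.
Proposition~\ref{pro:locality} therefore gives
\begin{equation}\label{eq:covariance}
 |\Cov(Y_x,Y_y)|\leqslant C_{A,\theta}(1+d(x,y))^{-A}.
\end{equation}

Define \(\Xi_\infty\) on \(\C^m\) by~\eqref{eq:Gamma} and~\eqref{eq:Xi}
with \(j=n\), using \(F_\infty\), \(\Omega_\infty\), \(\psi_\infty\), and
replacing \(\omega_N\) and \(\beta\) by \(\omega_0\).  Fix \(x\in M\) and
use the coupling of Section~\ref{sec:local} in the scaled chart at \(x\).
There \(N\theta\) converges to the constant form \(\theta_x\).  For each
fixed coordinate \(w\), we have
\[
 Y_w\longrightarrow\langle\Xi_\infty,\chi_\infty(\cdot-w)\theta_x\rangle
 \quad\text{in probability}.
\]
Indeed, \(Z\), \(\Omega\) and \(\psi\) converge smoothly, while \(\Gamma\)
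converges pointwise off \(Z_\infty\) and is uniformly integrable
by~\eqref{eq:Gamma-moment}.  Tameness upgrades this to convergence in
\(L^2\).  By~\eqref{eq:covariance} and dominated convergence,
\(N^{-m}\Var Y_N(\theta)\to\int_M\mathcal Q(\theta_x)\,\omega^m/m!\), where
\[
 \mathcal Q(\eta):=\int_{\C^m}\Cov\bigl(
 \langle\Xi_\infty,\chi_\infty\eta\rangle,
 \langle\Xi_\infty,\chi_\infty(\cdot-w)\eta\rangle\bigr)\,\dd V(w).
\]
The quadratic form \(\mathcal Q\) is nonnegative, since the limit is
nonnegative for every \(\theta\).  It is \(U(m)\)-invariant, since the law
of \(F_\infty\) is.  The scalar and trace-free Hermitian matrices are
inequivalent irreducible representations of \(U(m)\).  Hence
\(\mathcal Q\) has the stated form, with \(q_1,q_2\geqslant0\).

\step{Positivity}
Take \(\theta=\omega\), and replace \(s\) by \(ts\) with \(t>0\).  This
leaves \(Z\), \(\Omega\) and \(\alpha\) unchanged.  It adds \(\log t^2\) to
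\(\log|s|^2\), and by~\eqref{eq:MA} it adds the same constant to \(\psi\).
Thus \(Y_N(\omega)\) increases by \(c_N\log t^2\), where
\[
 c_N=\pi^{-k}\sum_{i<k}\int_M\alpha^i\wedge\omega_N^{k-i}\wedge\beta^n
 +\sum_{i<n}\int_Z\Omega^i\wedge\beta^{n-1-i}\wedge\omega_N.
\]
For \(i<k\), the current \(\alpha^i\) is cohomologous to \(\omega_N^i\),
and \(\Omega\) is cohomologous to \(\beta\) on \(Z\).  Therefore \(c_N\) is
deterministic and \(c_N\sim m\pi^{-k}N^m\int_M\omega^m\).  With \(\|s\|\)
the \(L^2\)-norm of \(s\), we get
\[
 Y_N(\omega)=c_N\log\|s\|^2+\langle\Xi(s/\|s\|),\omega_N\rangle.
\]
The two terms are independent.  The variable \(\|s\|^2\) has a gamma law
of shape \(D=k\dim H^0(M,L^N)=O(N^m)\), so
\(\Var\log\|s\|^2=\sum_{j\geqslant D}j^{-2}\geqslant1/D\).  It follows that
\(\Var Y_N(\omega)\geqslant cN^m\), and hence \(q_1>0\).
\end{proof}

\subsection{Gaussian limit}

\begin{proof}[Proof of Main Theorem~\ref{thm:clt}]
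Put \(\theta=\ddc f\).  Lemma~\ref{lem:mass} gives
\(\E Y_N(\theta)=O(N^m)\), so~\eqref{eq:X-Y} proves the formula for the
mean.  By Stokes' theorem, \(\int_M\theta^2\wedge\omega^{m-2}=0\).  This
says that \(|\theta|_{\mathrm{HS}}^2\) and \((\tr\theta)^2\) have the same
integral.  Since \(\tr\theta=-\Delta_\omega f/4\),
Proposition~\ref{pro:variance} and~\eqref{eq:X-Y} give the variance formula
with
\[
 \kappa_{m,k}=\frac{(2k)^{2n}}{16(n!)^2}
 \Bigl(q_1+\frac{m-1}mq_2\Bigr)>0.
\]

Let \(\ell=N^{1/10}\), and let \(\widetilde Y_x\) be the conditional
expectation of \(Y_x\) in~\eqref{eq:local-terms} given the noise on
\(B(x,\ell)\).  By Jensen's inequality and
Proposition~\ref{pro:locality}, the variable
\(\widetilde Y=\int_M\widetilde Y_x\,\dd V(x)\) satisfies
\(\|Y_N(\theta)-\widetilde Y\|_2\to0\).  The joint cumulant of
\(\widetilde Y_{x_1},\ldots,\widetilde Y_{x_p}\) is bounded by tameness.  It
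vanishes unless the balls \(B(x_i,\ell)\) have connected union.  The
\(p\)-th cumulant of \(N^{-m/2}\widetilde Y\) is therefore
\[
 O\bigl(N^{m-mp/2}\ell^{2m(p-1)}\bigr)=O\bigl(N^{m(8-3p)/10}\bigr),
\]
which tends to zero for \(p\geqslant3\).  The second cumulant has a
positive limit because \(f\) is nonconstant.  The method of moments
and~\eqref{eq:X-Y} complete the proof.
\end{proof}

\section{The Laplace spectrum}\label{sec:spectrum}

In this section and the next, \(r=\lceil\log N\rceil\), and \(\Lambda\)
denotes a power \((\log N)^C\) whose exponent may change from line to line.
An event is \emph{overwhelming} if its probability is \(1-O(N^{-A})\) for
every \(A\).  By Markov's inequality with \(p=r^2\), a tame variable
exceeds \(\Lambda\) with probability at most \(e^{-r^2}\).
Lemmas~\ref{lem:tails} and~\ref{lem:mass},
Proposition~\ref{pro:apriori}, and a union bound over \(\mathcal X\) thus
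give an overwhelming event on which
\begin{equation}\label{eq:global}
 T\leqslant r,\qquad H\leqslant r^2,\qquad |\psi|\leqslant\Lambda,\qquad
 e^{k\psi}\leqslant\Lambda,\qquad \omega_N|_Z\leqslant\Lambda\Omega,
\end{equation}
and on which \(\Xi_j\) and \(\Omega^j\wedge[Z]\) have mass at most
\(\Lambda\) in every unit ball.

We normalize the volume and energy on \(Z\) by
\[
 \nu:=\frac{\pi^k}{m!}\Omega^n,\qquad
 \mathcal E(u,v):=\frac mn\int_Z\langle\nabla u,\nabla v\rangle_\Omega\,\dd\nu,
 \qquad \mathcal E(u):=\mathcal E(u,u).
\]
The operator associated with \(\mathcal E\) in \(L^2(\nu)\) is
\(\mathsf A=\frac mn\Delta_\Omega\).  We compare it with the Laplacian
\(\mathsf B\) of \((M,\omega_N)\).  All functions are real.  The norms of
\(L^2(\nu)\) and \(L^2(M,\dd V)\) are written \(\|\cdot\|_\nu\) and
\(\|\cdot\|\).

\subsection{Transverse shells and a local Poincar\'e inequality}

\begin{lem}\label{lem:shell}
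The following event is overwhelming.  For every \(x\in\mathcal X\) and
\(R_0\in\{r^4,r^5\}\), there is \(R\in[R_0,2R_0]\) such that
\(|s|+\sigma\geqslant r^{-11m}\) on the shell \(S_{3r}\) of radius \(R\) in
the scaled chart at \(x\).
\end{lem}

\begin{proof}
Consider the radii \(R_0+10ri\), \(1\leqslant i\leqslant r^2\).  The
corresponding shells \(E_i=S_{5r}\) are disjoint, so the sections
\(s^{E_i}\) are independent.  Each shell is covered by \(Cr^{10m}\) unit
balls.  By Lemma~\ref{lem:tails}, \(s^{E_i}\) satisfies the required bound
on the \(i\)-th shell, with \(2r^{-11m}\) in place of \(r^{-11m}\), with
probability at least \(1/2\).  All these trials fail with probability at
most \(2^{-r^2}\).  By Lemma~\ref{lem:resample}, it is overwhelming that
\(\|s-s^{E_i}\|_{\mathscr C^1}\leqslant1/N\) on the \(i\)-th shell
\(S_{3r}\) for every \(i\).  A union bound over \(x\) finishes the proof.
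\end{proof}

For the rest of this section we work on the intersection of these
overwhelming events.  The remaining arguments are deterministic.

\begin{pro}\label{pro:poincare}
Let \(x\in\mathcal X\).  Then \(\nu(B(x,4r^4))\geqslant\Lambda^{-1}\), and
for each \(u\in W^{1,2}(Z)\) there is a number \(c_x\) such that
\[
 \int_{Z\cap B(x,r^5/2)}|u-c_x|^2\,\dd\nu
 \leqslant\Lambda\int_{Z\cap B(x,3r^5)}|\nabla u|_\Omega^2\,\dd\nu.
\]
\end{pro}

\begin{proof}
Lemma~\ref{lem:lefschetz} applies to both shells given by
Lemma~\ref{lem:shell}.  On the part of \(Z\) in either shell,
\(J\geqslant\Lambda^{-1}\).  Thus~\eqref{eq:MA} and~\eqref{eq:global} give
\(\Omega^n\leqslant\Lambda\omega_N^n\) there, and consequently
\begin{equation}\label{eq:comparable}
 \Lambda^{-1}\omega_N\leqslant\Omega\leqslant\Lambda\omega_N
 \qquad\text{on }Z\cap S_{3r}.
\end{equation}
There is \(\eta=\Lambda^{-1}\) such that every point of this set has a
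patch of radius \(8\eta\).  The smaller shell contains such a patch, which
proves the volume bound.  We now use the larger shell, of radius
\(R\in[r^5,2r^5]\).

\step{The shell}
Let \(Y\) be the connected set from Lemma~\ref{lem:lefschetz}, and let
\(\{y_i\}\) be a maximal \(\eta\)-separated subset of \(Y\) for the ambient
distance.  It has at most \(\Lambda\) points.  Let \(V_i\) be the patch of
radius \(8\eta\) at \(y_i\).  The Euclidean Poincar\'e inequality
and~\eqref{eq:comparable} give constants \(u_i\) with
\[
 \int_{V_i}|u-u_i|^2\,\dd\nu\leqslant\Lambda I,\qquad
 I:=\int_{Z\cap S_{3r}}|\nabla u|_\Omega^2\,\dd\nu.
\]
If \(B(y_i,\eta)\) meets \(B(y_j,\eta)\), then \(V_i\cap V_j\) contains
\(Z\cap B(y_i,\eta)\), which has measure at least \(\Lambda^{-1}\).  In this
case \(|u_i-u_j|^2\leqslant\Lambda I\).  The balls \(B(y_i,\eta)\) cover
the connected set \(Y\), so any two are joined by a chain of at most
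\(\Lambda\) intersecting balls.  With \(c_x=u_1\), we obtain
\begin{equation}\label{eq:shell-poincare}
 \int_{Z\cap S_r}|u-c_x|^2\,\dd\nu\leqslant\Lambda I.
\end{equation}

\step{The interior}
On \(Z\cap\{|z|<R+r\}\), equation~\eqref{eq:MA} gives
\(\Omega=\ddc\Phi\), where
\[
 \Phi=\varphi+\frac1k\log\det(\varphi_{a\bar b})+\psi,\qquad
 |\Phi|\leqslant\Lambda.
\]
The function \(w=1+\sup\Phi-\Phi\) satisfies \(1\leqslant w\leqslant\Lambda\)
and \(\Delta_\Omega w=4n\).  For \(v\) compactly supported in this part of
\(Z\), integration by parts yields
\[
 4n\int\frac{v^2}w\,\dd\nu
 =\int\Bigl(\frac{2v}w\langle\nabla v,\nabla w\rangle_\Omega
 -\frac{v^2}{w^2}|\nabla w|_\Omega^2\Bigr)\dd\nu
 \leqslant\int|\nabla v|_\Omega^2\,\dd\nu.
\]
Apply this to \(v=\chi(u-c_x)\), where \(\chi\) is a radial cutoff equal to
one for \(|z|\leqslant R\) and to zero for \(|z|\geqslant R+1\).  Since
\(|\nabla\chi|_\Omega\leqslant\Lambda\), the term containing
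\(\nabla\chi\) is controlled by~\eqref{eq:shell-poincare}.
\end{proof}

\subsection{Comparison at low frequencies}

For \(0<\mu\leqslant1\), let \(\mathcal H_\mu\) be the span of the
eigenfunctions of \(\mathsf B\) with eigenvalue at most \(\mu\).  We use
the same letter for a function on \(M\) and its restriction to \(Z\).

\begin{lem}\label{lem:comparison}
For \(f,g\in\mathcal H_1\),
\begin{align}
 \bigl|\|f\|_\nu^2-\|f\|^2\bigr|
 &\leqslant\Lambda\|f\|\,\|\mathsf Bf\|+CN^{-1}\|f\|^2,\label{eq:norm}\\
 |\mathcal E(f,g)-\langle\mathsf Bf,g\rangle|
 &\leqslant\Lambda\|\mathsf Bf\|\,\|\mathsf Bg\|,\label{eq:energy}\\
 \|\mathsf Af\|_\nu&\leqslant\Lambda\|\mathsf Bf\|.\label{eq:operator}
\end{align}
Moreover, for every \(u\in W^{1,2}(Z)\) and \(0<\mu\leqslant1\), there is
\(g\in\mathcal H_\mu\) with
\begin{equation}\label{eq:approximation}
 \|u-g\|_\nu^2\leqslant\Lambda\mu^{-1}\mathcal E(u).
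\end{equation}
\end{lem}

\begin{proof}
For each integer \(i\geqslant0\), the seminorms \(\|\nabla^if\|\) and
\(\|\mathsf B^{i/2}f\|\) are equivalent.  The constants do not depend on
\(N\), because both seminorms scale in the same way.  Sobolev embedding on
unit balls gives, for smooth \(f\) and \(0\leqslant j\leqslant2\),
\begin{equation}\label{eq:sampling}
 \sum_{x\in\mathcal X}\sup_{B(x,1)}|\nabla^jf|^2
 \leqslant C\sum_{i=j}^{j+m+1}\|\mathsf B^{i/2}f\|^2.
\end{equation}
For \(f\in\mathcal H_1\), the right side is at most
\(C\|\mathsf B^{j/2}f\|^2\).

Pair~\eqref{eq:Xi}, for \(j=n\), with \(\pi^kf^2/m!\).  The smooth term is
\((1+O(N^{-1}))\|f\|^2\).  The mass bound for \(\Xi_n\)
and~\eqref{eq:sampling} bound the other term by
\[
 \Lambda\sum_{x\in\mathcal X}\sup_{B(x,1)}
 \bigl(|f||\nabla^2f|+|\nabla f|^2\bigr)
 \leqslant\Lambda\|f\|\,\|\mathsf Bf\|.
\]
This proves~\eqref{eq:norm}.

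Next put \(\gamma=\frac{\sqrt{-1}}2\partial f\wedge\bar\partial f\).  Then
\(\ddc\gamma=-(\ddc f)^2\), and
\[
 \mathcal E(f)=\frac{4m\pi^k}{m!}\int_Z\gamma\wedge\Omega^{n-1},\qquad
 \langle\mathsf Bf,f\rangle=\frac{4m}{m!}\int_M\gamma\wedge\omega_N^{m-1}.
\]
By~\eqref{eq:Xi} for \(j=n-1\), these numbers differ by at most
\(CN^{-1}\langle\mathsf Bf,f\rangle+\Lambda\|\mathsf Bf\|^2\).  The first
term is at most \(C\|\mathsf Bf\|^2\), since the least positive eigenvalue
of \(\mathsf B\) is \(\lambda_1(M,\omega)/N\).  Polarization
gives~\eqref{eq:energy}.

Restriction to \(Z\) commutes with \(\ddc\).  Hence~\eqref{eq:global} gives
\(|\mathsf Af|\leqslant\Lambda|\nabla^2f|\) on \(Z\).  The mass bound for
\(\nu\) and~\eqref{eq:sampling} imply~\eqref{eq:operator}.

Finally, take a partition of unity \(\{\zeta_x\}_{x\in\mathcal X}\)
subordinate to the balls \(B(x,2)\), with uniformly bounded derivatives.
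Set \(U=\sum_xc_x\zeta_x\), with \(c_x\) from
Proposition~\ref{pro:poincare}.  If \(x,y\in\mathcal X\) and
\(d(x,y)\leqslant3\), then \(B(x,r^5/2)\) and \(B(y,r^5/2)\) both contain
\(B(x,4r^4)\).  Therefore
\[
 |c_x-c_y|^2\leqslant\Lambda\int_{Z\cap B(x,4r^5)}|\nabla u|_\Omega^2\,\dd\nu.
\]
The balls \(B(x,4r^5)\) have overlap at most \(\Lambda\), and
\(U-c_x=\sum_y(c_y-c_x)\zeta_y\) on \(B(x,1)\).  Summing over \(x\) gives
\[
 \|u-U\|_\nu^2+\sum_{i=1}^{m+1}\|\mathsf B^{i/2}U\|^2
 \leqslant\Lambda\mathcal E(u).
\]
Let \(g\) be the orthogonal projection of \(U\) onto \(\mathcal H_\mu\).
Then \(\|U-g\|^2\leqslant\mu^{-1}\|\mathsf B^{1/2}U\|^2\) and
\(\|\mathsf B^{i/2}(U-g)\|\leqslant\|\mathsf B^{i/2}U\|\).  Applying
\eqref{eq:sampling} to \(U-g\), with \(j=0\),
proves~\eqref{eq:approximation}.
\end{proof}

\subsection{Comparison of the eigenvalues}

\begin{proof}[Proof of Main Theorem~\ref{thm:spectrum}]
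Let \(\mu_j=\lambda_j(M,\omega)/N\) be the eigenvalues of \(\mathsf B\).
Fix a power \(\Lambda_0\) of \(\log N\) for which~\eqref{eq:norm}
and~\eqref{eq:energy} hold and the coefficient \(CN^{-1}\)
in~\eqref{eq:norm} is at most \(\Lambda_0\mu_1\).  Set
\(\mathcal H=\mathcal H_{1/(8\Lambda_0)}\).  By~\eqref{eq:norm}, the norms
\(\|\cdot\|_\nu\) and \(\|\cdot\|\) agree on \(\mathcal H\) up to a factor
of two.  Let \(\tilde\mu_j\), \(0\leqslant j<\dim\mathcal H\), be the
eigenvalues of \(\mathcal E\) relative to \(\|\cdot\|_\nu^2\) on
\(\mathcal H\).

\step{The eigenvalues on \(\mathcal H\)}
Fix \(1\leqslant j<\dim\mathcal H\).  On the span of the eigenfunctions of
\(\mathsf B\) of index at most \(j\),
\[
 \mathcal E(f)\leqslant\mu_j(1+\Lambda_0\mu_j)\|f\|^2,\qquad
 \|f\|_\nu^2\geqslant(1-2\Lambda_0\mu_j)\|f\|^2.
\]
On the span of those in \(\mathcal H\) of index at least \(j\), we have
\(\mu_j\|f\|\leqslant\|\mathsf Bf\|\).  With
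\(\mu'=\mu_j-3\Lambda_0\mu_j^2\), it follows that
\[
 \mathcal E(f)-\mu'\|f\|_\nu^2
 \geqslant\langle(\mathsf B-3\Lambda_0\mathsf B^2-\mu')f,f\rangle\geqslant0,
\]
because \(t-3\Lambda_0t^2\) increases on \([0,1/(8\Lambda_0)]\).  The
min--max principle gives
\begin{equation}\label{eq:ritz}
 |\tilde\mu_j^{-1}-\mu_j^{-1}|\leqslant8\Lambda_0.
\end{equation}
If we set \(\tilde\mu_j^{-1}=0\) for \(j\geqslant\dim\mathcal H\), this
holds for all \(j\geqslant1\).

\step{The orthogonal complement}
Suppose that \(w\in W^{1,2}(Z)\) is \(\mathcal E\)-orthogonal to
\(\mathcal H\).  By~\eqref{eq:approximation}, there is \(g\in\mathcal H\)
with \(\|w-g\|_\nu^2\leqslant\Lambda\mathcal E(w)\).  Subtract a common
constant from \(w\) and \(g\) so that \(\int_Mg\,\dd V=0\), and choose
\(f\in\mathcal H\) with \(\mathsf Bf=g\).  By~\eqref{eq:energy},
orthogonality and~\eqref{eq:operator},
\[
 \tfrac78\|g\|^2\leqslant\mathcal E(g,f)=\mathcal E(g-w,f)
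 =\langle g-w,\mathsf Af\rangle_\nu
 \leqslant\Lambda\,\mathcal E(w)^{1/2}\|g\|.
\]
Thus \(\|g\|_\nu^2\leqslant\Lambda\mathcal E(w)\), and
\begin{equation}\label{eq:complement}
 \min_{c\in\R}\|w-c\|_\nu^2\leqslant\Lambda\mathcal E(w).
\end{equation}

\step{Conclusion}
Give \(W^{1,2}(Z)/\R\) the inner product \(\mathcal E\).  On this space
\(\mathsf G=\mathsf A^{-1}\) is compact and positive, with quadratic form
\(\min_c\|u-c\|_\nu^2\).  Let \(\mathsf P\) be the orthogonal projection
onto \(\mathcal H/\R\), and write
\[
 \mathsf G=\mathsf G^{1/2}\mathsf P\mathsf G^{1/2}
 +\mathsf G^{1/2}(1-\mathsf P)\mathsf G^{1/2}.
\]
The first summand has the same nonzero eigenvalues as \(\mathsf{PGP}\),
namely the numbers \(\tilde\mu_j^{-1}\).  The second has the same norm as
\((1-\mathsf P)\mathsf G(1-\mathsf P)\), which is at most \(\Lambda\)
by~\eqref{eq:complement}.  Weyl's inequality and~\eqref{eq:ritz} show that
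the \(j\)-th eigenvalue of \(\mathsf G\) is within \(\Lambda\) of
\(\mu_j^{-1}\) for every \(j\geqslant1\).  Since
\(\mathsf A=(2km/n)\Delta_{\omega_\KE}\), this is the assertion.
\end{proof}

\section{The hyperbolic systole}\label{sec:systole}

Let \(n=1\).  By Gauss--Bonnet and~\eqref{eq:MA},
\(4\pi(\mathsf g_N-1)=2k\int_Z\beta\), so
\(\log\mathsf g_N=m\log N+O(1)\).  We use the annuli
\[
 \mathbb A_a:=\{\zeta\in\C:e^{-a}<|\zeta|<e^a\},\qquad a\geqslant2.
\]
In the complete hyperbolic metric of \(\mathbb A_a\), the unit circle has
length \(\pi^2/a\), and the subannulus \(e^{1-a}<|\zeta|<e^{a-1}\) has
diameter at most \(C\log a\).  If \(\phi\) is holomorphic on
\(\mathbb A_a\), its \(j\)-th Laurent coefficient has modulus at most
\(e^{-|j|a}\sup|\phi|\).  Hence
\begin{equation}\label{eq:laurent}
 |\phi(\zeta)-\phi(1)|\leqslant Ce^{-a}\sup|\phi|
 \qquad\text{for }|\zeta|=1.
\end{equation}

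\subsection{Short geodesics force a small Jacobian}

\begin{pro}\label{pro:sys-lower}
With probability tending to one,
\(4\pi^2/\sys\leqslant m\log N+C\log\log N\).
\end{pro}

\begin{proof}
Assume~\eqref{eq:global}, and set \(a=\frac m4\log N+C_1\log\log N\).  The
exponents in \(\Lambda\) below do not depend on \(C_1\).  Suppose that
\(Z\) has a closed geodesic \(\gamma\) of length at most \(\pi^2/(a+1)\).
The associated annular covering restricts to a holomorphic map
\(\phi:\mathbb A_{a+1}\to Z\) that sends the unit circle to \(\gamma\).  By
the Schwarz lemma, \(\phi(\mathbb A_a)\) has hyperbolic diameter at most
\(C\log a\).  By~\eqref{eq:global}, it lies in \(\{|z|\leqslant\Lambda\}\)
in the scaled chart at \(y=\phi(1)\).  Now~\eqref{eq:laurent} gives
\(\gamma\subset B(y,\Lambda e^{-a})\).

The loop \(\gamma\) is not contractible, so no patch at \(y\) contains it.
This forces \(\sigma(y)\leqslant\Lambda e^{-a}\).  Since \(T\leqslant r\),
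there is a deterministic \(\delta=\Lambda e^{-a}\) such that
\(Z\cap B(y,e^{-a})\) is contained in
\[
 Z^\delta:=\{p\in Z:\sigma(p)\leqslant\delta,\ |\nabla s(p)|\leqslant r\}.
\]
By Lelong's inequality, \(Z^\delta\) then has \(\omega_N\)-area at least
\(ce^{-2a}\).

The real normal Jacobian of \(s\) along \(Z\) is \(J^2\), and
\(J^2\leqslant\Lambda\delta^2\) when \(\sigma\leqslant\delta\) and
\(|\nabla s|\leqslant r\).  The Kac--Rice formula
and~\eqref{eq:small-sigma} give
\[
 \E\operatorname{area}(Z^\delta)\leqslant\Lambda\delta^2
 \int_M\Pp\bigl(\sigma(p)\leqslant\delta\mid s(p)=0\bigr)\,\dd V(p)
 \leqslant\Lambda N^m\delta^6.
\]
By Markov's inequality, the probability that~\eqref{eq:global} holds and
\(\gamma\) exists is at most \(\Lambda N^me^{-4a}\).  This tends to zero
when \(C_1\) is large.
\end{proof}

\subsection{Approximate nodes produce short geodesics}

Consider the nodal model \(F^0(z)=(z_1z_2,z_3,\ldots,z_m)\).  In this
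subsection \(\|\cdot\|_\infty\) is the supremum norm on \(\{|z|<2\}\).  The
implicit function theorem and the holomorphic Morse lemma with parameters
give \(\varepsilon_0,\varepsilon_1>0\) with the following property.  If
\(F\) is holomorphic and \(\|F-F^0\|_\infty<3\varepsilon_0\), then a part
of the surface \(\{F_2=\cdots=F_k=0\}\) has uniformly bi-Lipschitz
holomorphic coordinates \(|w_1|,|w_2|<\varepsilon_1\) in which
\[
 F_1=w_1w_2-t(F).
\]
For \(k=1\), the surface is the ambient ball.  The function \(t\) is
holomorphic and Lipschitz in \(F\), and
\(t(F^0+(\xi,0,\ldots,0))=-\xi\).  When \(t=t(F)\) is small and nonzero,
the map \(\zeta\mapsto(\sqrt t\,\zeta,\sqrt t/\zeta)\) embeds
\(\mathbb A_a\) in \(F^{-1}(0)\), where
\begin{equation}\label{eq:neck}
 a=\tfrac12\log(1/|t|)+\log\varepsilon_1.
\end{equation}
Both halves \(|\zeta|>1\) and \(|\zeta|<1\) have ambient diameter at least
\(c\).

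\begin{lem}\label{lem:node}
In every scaled chart, and also for \(F=F_\infty\),
\[
 \Pp\bigl(\|F-F^0\|_\infty<2\varepsilon_0,\ |t(F)|<\delta\bigr)
 \geqslant c\delta^2,\qquad 0<\delta\leqslant1.
\]
\end{lem}

\begin{proof}
Gaussian regression on \(\xi=F_1(0)\) writes
\(F=\widehat F+(\xi p,0,\ldots,0)\), with \(\widehat F\) independent of
\(\xi\) and \(p\) deterministic.  By Theorem~\ref{thm:kernel}(i),
\(p\to1\) uniformly.  Also, \(\widehat F\) converges in law to
\(F_\infty\) with the constant term of its first component removed.  The
support of this law contains \(F^0\).  For each fixed \(\varepsilon>0\),
the event \(\|\widehat F-F^0\|_\infty<\varepsilon\) therefore has
probability bounded below, uniformly in the chart and in large \(N\).

On this event, for small \(\varepsilon\) and large \(N\), we have
\(\|F-F^0\|_\infty<2\varepsilon_0\) and \(|t(F)+\xi|<\varepsilon_0/4\)
whenever \(|\xi|\leqslant\varepsilon_0\).  By Rouch\'e's theorem, \(t(F)\)
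vanishes for some \(|\xi|<\varepsilon_0/2\).  The Lipschitz bound gives
\(|t(F)|<\delta\) on a disc of radius \(c\delta\) around this value.  The
density of \(\xi\) is bounded below on that disc.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:systole}]
Choose at least \(cN^mr^{-2m}\) disjoint balls \(E_i=B(x_i,r)\), and set
\(\delta^2=N^{-m}r^{2m+1}\).  The sections \(s^{E_i}\) are independent.
With probability at least \(1-e^{-cr}\), the event of
Lemma~\ref{lem:node} occurs for some \(s^{E_i}\) in the chart at \(x_i\).
By Lemma~\ref{lem:resample}, it is overwhelming that
\(|s-s^{E_i}|\leqslant N^{-m}\) on \(B(x_i,3)\) for every \(i\).  Hence,
with probability tending to one, \(s\) itself satisfies
\(\|F-F^0\|_\infty<3\varepsilon_0\) and \(|t(F)|<2\delta\) in one of these
charts.  Since \(Z\) is smooth, \(t(F)\ne0\).  By~\eqref{eq:neck}, \(Z\)
contains an embedded annulus \(\mathbb A_a\) with
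\[
 4a\geqslant m\log N-C\log\log N.
\]

We check that its unit circle is not contractible in \(Z\)
when~\eqref{eq:global} holds.  Otherwise the embedding lifts to an
injective holomorphic map \(\phi\) from \(\mathbb A_a\) to the unit disc,
normalized by \(\phi(1)=0\).  By~\eqref{eq:laurent}, the image of the unit
circle lies in a disc of radius \(Ce^{-a}\) about zero.  By the Jordan
curve theorem, so does the image of one half of the annulus.  This half has
hyperbolic diameter at most \(Ce^{-a}\), and hence ambient diameter at most
\(\Lambda e^{-a}\) by~\eqref{eq:global}.  This contradicts the lower bound
stated after~\eqref{eq:neck}.

By the Schwarz lemma, the unit circle has hyperbolic length at most
\(\pi^2/a\) in \(Z\).  Therefore \(4\pi^2/\sys\geqslant4a\).  Together with
Proposition~\ref{pro:sys-lower} and \(\log\mathsf g_N=m\log N+O(1)\), this
proves the theorem.
\end{proof}

\begin{rmk}\label{rmk:not-plane}
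For \(n=1\), the limit in Main Theorem~\ref{thm:local} is not the
hyperbolic plane.  By Lemma~\ref{lem:node}, with positive probability
\(Z_\infty\) contains an annulus as above with \(a\) as large as we wish.
A disc in \(Z_\infty\) bounded by its unit circle would contain one half of
the annulus.  By the maximum principle, the disc would also lie in the
convex hull of that circle, whose diameter is \(O(e^{-a})\).  So the circle
is not contractible.
\end{rmk}

\end{document}
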